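\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\cH}{\mathcal H}
\newcommand{\cF}{\mathcal F}
\newcommand{\cB}{\mathcal B}
\newcommand{\cG}{\mathcal G}
\newcommand{\cY}{\mathcal Y}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title[KP-I lump type solutions]{Classification, nondegeneracy and Morse index of all KP-I lump type solutions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine all nonzero real solutions of the KP-I travelling wave equation that tend to zero at infinity. They form families $u_{k,c}$, with $k\ge1$ and $c\in\C^k$. Every $u_{k,c}$ is nondegenerate, with a kernel of dimension $2k$, and has Morse index $k^2$. For $k\ge2$ it is orbitally unstable.
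\end{abstract}

\maketitle

\section{Introduction and statement of the main results}

The KP-I equation
\begin{equation}\label{KP}
\partial_x\left(\partial_tu+\partial_x^3u+3\partial_x(u^2)\right)-\partial_y^2u=0
\end{equation}
is an integrable model for weakly two-dimensional long waves \cite{KP}. Its travelling waves $u(x-t,y)$ are the solutions of the elliptic Boussinesq equation
\begin{equation}\label{Bou}
\partial_x^2\left(\partial_x^2u-u+3u^2\right)-\partial_y^2u=0 .
\end{equation}
By a \emph{lump type solution} we mean a smooth, real, nonzero solution of \eqref{Bou} that tends to zero as $r=\sqrt{x^2+y^2}\to\infty$. The simplest one is the classical lump \cite{MZ,SA},
\[
Q=2\partial_x^2\ln(x^2+y^2+3).
\]
Liu and Wei \cite{LW} proved that $Q$ is nondegenerate, has Morse index one and is orbitally stable. Their nondegeneracy theorem has since been used to construct travelling waves of the Gross--Pitaevskii equation \cite{LWWY} and of the gravity-capillary water wave problem \cite{GLLWY}.

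There are many other lump type solutions. For each $k$, solutions $2\partial_x^2\ln\tau$ with $\tau$ a polynomial of degree $k(k+1)$ were found in \cite{PS}, and families with $k$ complex parameters in \cite{GPS,YY}. Liu, Wei and Yang \cite{LWY1} proved that a lump type solution has this form if it decays at some algebraic rate, and that the even one is unique when $k(k+1)\le600$. They left open the removal of the rate assumption, the complete classification, the uniqueness of the even solution for all $k$, and the computation of the Morse indices. In \cite{LWY2} they proved nondegeneracy and studied the Morse index for an explicit family with $k=2$. They also suggested an induction for larger $k$, without carrying it out, and predicted that the space of solutions has dimension $2k$. As far as we know, neither nondegeneracy nor the Morse index has been established for any $k\ge3$.

We settle these questions for all $k$. The first result is the classification.

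\begin{theorem}\label{T1}
For each $k\ge1$ there is a family of lump type solutions $u_{k,c}$, $c\in\C^k$, rational in $x,y,\re c,\im c$, with
\begin{equation}\label{asy}
u_{k,c}=2k(k+1)\frac{y^2-x^2}{r^4}+O(r^{-3}).
\end{equation}
Every lump type solution equals $u_{k,c}$ for exactly one pair $(k,c)$. The solution $u_{k,c}$ is even in both $x$ and $y$ if and only if $c=0$.
\end{theorem}

In particular $Q=u_{1,0}$. The next theorem extends the main theorem of \cite{LW} to every lump type solution.

\begin{theorem}\label{T2}
Let $u=u_{k,c}$, and let $\phi$ be a smooth solution of
\[
\partial_x^2\left(\partial_x^2\phi-\phi+6u\phi\right)-\partial_y^2\phi=0
\]
that tends to zero at infinity. Then $\phi$ is a linear combination of the $2k$ linearly independent functions
\[
\frac{\partial u_{k,c}}{\partial\re c_j},\qquad\frac{\partial u_{k,c}}{\partial\im c_j},\qquad j=1,\dots,k.
\]
\end{theorem}

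Let $E$ be the energy space, with $\|f\|^2=\int f_x^2+f^2+(\partial_x^{-1}f_y)^2$. The Morse index of $u$ is the number of negative eigenvalues of
\[
\mathcal L=-\partial_x^2+1-6u+\partial_x^{-2}\partial_y^2 .
\]
Equivalently, it is the largest dimension of a subspace of $E$ on which the quadratic form of $\mathcal L$ is negative definite.

\begin{theorem}\label{T3}
The Morse index of $u_{k,c}$ is $k^2$.
\end{theorem}

For $k=2$ this gives $4$, whereas the arXiv version of \cite{LWY2} states the value $3$; see Remark \ref{R}. Together with \cite{LW}, the last theorem shows that the translates of $Q$ are the only orbitally stable lump type solutions.

\begin{theorem}\label{T4}
Let $k\ge2$ and $c\in\C^k$. There are $\delta>0$, times $t_n>0$ and smooth real solutions $u_n\in C(\R;E)$ of \eqref{KP}, rational in $x,y,t$, such that
\[
\|u_n(0)-u_{k,c}\|\to0,\qquad\inf_{X_0\in\R^2}\|u_n(t_n)-u_{k,c}(\cdot+X_0)\|\ge\delta .
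\]
\end{theorem}

Slow splitting of such bound states was described by Gorshkov, Pelinovsky and Stepanyants \cite{GoPS}. Theorem \ref{T4} concerns the orbit under translations. We do not address the stability of the whole set $\{u_{k,c}:c\in\C^k\}$.

The proofs use the eigenfunction $\psi$ of the Lax pair in place of the B\"acklund transformations of \cite{LW,LWY2}. We define $u_{k,c}$ by imposing linear conditions on $\psi$ at two values of the spectral parameter. This way of producing rational solutions is due to Krichever \cite{Kr1}; see also \cite{Wi}, and \cite{DG} for the local conditions. For the classification we show, as in \cite{LWY1}, that the Beals--Coifman eigenfunction \cite{BC} of a lump type solution is rational in the spectral parameter. A Wronskian identity then forces the linear conditions.

Theorems \ref{T2} and \ref{T3} rest on a completeness relation for products of eigenfunctions. Relations of this kind are classical for KdV \cite{Sa} and for periodic KP \cite{Kr2}. Here the discrete part is a single residue. As a result, the second variation is a sum of squares plus the real part of an explicit complex quadratic form of finite rank, see \eqref{energy}, and the index can be counted. No result of \cite{LW,LWY1,LWY2} is used in the proofs.

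Section \ref{S2} introduces the Lax pair and the solutions $u_{k,c}$. Theorem \ref{T1} is proved in Section \ref{S3}, Theorem \ref{T2} in Section \ref{S4}, and Theorems \ref{T3} and \ref{T4} in Section \ref{S5}.

\section{Preliminaries}\label{S2}

From now on we replace $u(x,y)$ by $12u(2\sqrt3x,4\sqrt3y)$. Equation \eqref{Bou} becomes
\begin{equation}\label{B}
u_{xxxx}-12u_{xx}-3u_{yy}+3(u^2)_{xx}=0 .
\end{equation}
For real $v$ and $u=v_x$, put
\[
\mathcal N(v)=u_{xxx}+6uu_x-12u_x-3v_{yy}.
\]
Then \eqref{B} reads $\partial_x\mathcal N=0$. In the frame moving with the wave, and with time rescaled, \eqref{KP} reads $\partial_x(u_t+\mathcal N)=0$. The linearization of $\mathcal N$ is
\[
Aw=w_{xxxx}-12w_{xx}-3w_{yy}+6(uw_x)_x .
\]
We write $X=(x,y)$, $z=x+2iy$ and $\langle f,g\rangle=\int_{\R^2}fg$, without conjugation. We denote by $S^n$ the class of smooth functions with $|\partial^\alpha f|\le C_\alpha(1+r)^{n-|\alpha|}$ for all $\alpha$.

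\subsection{The Lax pair}
Let
\[
H=\partial_x^2+u,\qquad P=\partial_x^3+\left(\tfrac32u-3\right)\partial_x+\tfrac34u_x-\tfrac{3i}4v_y .
\]
The transpose of $P$ is $P^t=-\overline P$, and expanding the commutator gives
\begin{equation}\label{Lax}
P_y-i[H,P]=\tfrac i4\mathcal N(v).
\end{equation}

\begin{lemma}\label{square}
Suppose $P\psi=\Lambda\psi$, $\psi_y=iH\psi$ and $P^t\varphi=\Lambda'\varphi$, $\varphi_y=-iH\varphi$. Then $A(\psi\varphi)=4(\Lambda-\Lambda')(\psi\varphi)_x$.
\end{lemma}

\begin{proof}
Let $W=\psi\varphi$ and $M=\psi_{xxx}\varphi+\psi\varphi_{xxx}$. The equations in $y$ give
\[
W_y=i(\psi_x\varphi-\psi\varphi_x)_x,\qquad(\psi_x\varphi-\psi\varphi_x)_y=i\left(\tfrac43M-\tfrac13W_{xxx}+2u_xW\right).
\]
Hence $-3W_{yy}=(4M-W_{xxx}+6u_xW)_x$. The equations in $x$ give $M=(\Lambda-\Lambda')W-((\frac32u-3)W)_x$, and the claim follows.
\end{proof}

\subsection{The solutions $u_{k,c}$}
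Set
\[
\theta(\lambda)=\lambda x+i\lambda^2y,\qquad p(\lambda)=\lambda^3-3\lambda,\qquad f^*(\lambda)=\overline{f(-\bar\lambda)}.
\]
Then $\theta^*=-\theta$ and $p^*=-p$. Also $f^*=\bar f$ on $i\R$, and $\Res_{-1}f=-\overline{\Res_1f^*}$. Near $\lambda=1$ we use the coordinate $\kappa$ and the factor $\nu$ given by
\[
\kappa=(\lambda-1)\sqrt{(\lambda+2)/3},\qquad\nu=\sqrt{d\lambda/d\kappa},\qquad\nu(0)=1 .
\]
Thus $p=-2+3\kappa^2$. Let $V_k$ be the space of meromorphic germs of the form
\[
\kappa^{-k}h(\kappa^2)+O(\kappa^{k+1}),\qquad h\text{ holomorphic}.
\]
It is invariant under $\kappa\mapsto-\kappa$ and under multiplication by even holomorphic germs. A product of two of its elements has no residue.

We identify $c\in\C^k$ with the odd polynomial $c(\kappa)=\sum_{j=1}^kc_j\kappa^{2j-1}$. We consider the following conditions on a meromorphic function $\psi(\lambda)$:
\begin{equation}\label{C}
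e^{c}\nu\psi\in V_k,\qquad e^{-c}\nu\psi^*\in V_k .
\end{equation}
They are $\C$-linear in $\psi$ and do not involve $X$. If $\psi_1$ and $\psi_2$ satisfy them, then
\begin{equation}\label{nores}
\Res_{\lambda=\pm1}\psi_1\psi_2^*\,d\lambda=0 .
\end{equation}
Indeed, $\psi_1\psi_2^*d\lambda=(e^c\nu\psi_1)(e^{-c}\nu\psi_2^*)d\kappa$ near $1$. The residue at $-1$ is obtained from that of $\psi_1^*\psi_2$ at $1$.

\begin{lemma}\label{exist}
Fix $X$ and $c$, and consider functions $\psi=me^\theta$ satisfying \eqref{C}, with $m$ rational in $\lambda$ and having poles only at $\pm1$. If $m(\infty)=0$, then $m=0$. There is exactly one such function with $m(\infty)=1$. It is smooth in $(X,c)$, and $m$ is rational in $x,y,c,\bar c$.
\end{lemma}

\begin{proof}
If $m(\infty)=0$, then $mm^*=\psi\psi^*$ is $O(\lambda^{-2})$ and has no residues. Hence $\int_\R|m(is)|^2ds=0$.

The poles of $m$ have order at most $k$. After we remove the factors $e^{\pm\theta(1)}$, \eqref{C} consists of $2k$ linear equations for the $2k$ polar coefficients of $m$. The entries are polynomials in $x,y,c,\bar c$, and we have just shown that the matrix is invertible.
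\end{proof}

Let $\psi=me^\theta$ be this function. Write $m=1+m_1\lambda^{-1}+m_2\lambda^{-2}+\cdots$ and define
\[
v=-2m_1,\qquad u=u_{k,c}=v_x .
\]

\begin{proposition}\label{solves}
The function $v$ is real, $\psi_y=iH\psi$, $P\psi=p(\lambda)\psi$, and $\mathcal N(v)=0$.
\end{proposition}

\begin{proof}
The sum of the residues of $mm^*$ is $m_1-\bar m_1$, so $v$ is real. The function $\psi_y-iH\psi$ satisfies \eqref{C} and equals
\[
e^\theta\left(m_y-i(2\lambda m_x+m_{xx}+um)\right)=e^\theta O(\lambda^{-1}).
\]
It vanishes by Lemma \ref{exist}. The coefficient of $\lambda^{-1}$ gives $2m_{2,x}=-im_{1,y}-m_{1,xx}-um_1$, and therefore
\begin{equation}\label{Pp}
e^{-\theta}(P-p)\psi=3\lambda^2m_x+3\lambda m_{xx}+\tfrac32u\lambda m+\tfrac34u_x-\tfrac{3i}4v_y+O(\lambda^{-1})=O(\lambda^{-1}).
\end{equation}
Since $p$ is even in $\kappa$, the function $(P-p)\psi$ satisfies \eqref{C}, so it vanishes too. Now \eqref{Lax} gives $\mathcal N(v)\psi=0$.
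\end{proof}

The behaviour for large $r$ is governed by the modified spherical Bessel function
\[
\chi(\zeta)=\zeta^{k+1}(\zeta^{-1}\partial_\zeta)^k\frac{e^\zeta}\zeta=e^\zeta\Big(1+\sum_{j=1}^k\chi_j\zeta^{-j}\Big).
\]
Writing $e^\zeta=\cosh\zeta+\sinh\zeta$ shows that $\chi\in V_k$. We have $\chi''=q\chi$ with $q=1+k(k+1)\zeta^{-2}$, so $\chi_1=-k(k+1)/2$. The product $\rho=\chi(\zeta)\chi(-\zeta)=\sum_{n=0}^k\rho_n\zeta^{-2n}$ solves $\rho'''=4q\rho'+2q'\rho$. This gives
\[
\rho_0=1,\qquad2(n+1)\rho_{n+1}=(2n+1)\big(n(n+1)-k(k+1)\big)\rho_n .
\]
Hence $\rho_0,\dots,\rho_k$ are all nonzero, and so is $\chi_k$.

\begin{lemma}\label{large}
The polar coefficients of $m$ belong to $S^{-1}$. For large $r$ we have $v-2k(k+1)\re z^{-1}\in S^{-2}$, and, for $\kappa=\zeta/z$ and $|\zeta|=1$,
\begin{equation}\label{bessel}
e^{-\theta(1)}e^c\nu\psi-\chi(\zeta)\in S^{-1},\qquad e^{\theta(1)}e^{-c}\nu\psi^*-\chi(-\zeta)\in S^{-1}.
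\end{equation}
The bounds are uniform in $\zeta$ and locally uniform in $c$.
\end{lemma}

\begin{proof}
Write
\[
m=1+\sum_{j=1}^k\frac{\alpha_j}{(z(\lambda-1))^j}+\sum_{j=1}^k\frac{\beta_j}{(\bar z(\lambda+1))^j},
\]
and note that $\theta-\theta(1)=z(\lambda-1)+iy(\lambda-1)^2$. Express \eqref{C} through Laurent coefficients in $\zeta=z\kappa$. Up to terms of class $S^{-1}$ in its entries, the resulting linear system for $\alpha_j,\beta_j$ is
\[
e^\zeta\Big(1+\sum\alpha_j\zeta^{-j}\Big)\in V_k,\qquad e^{-\zeta}\Big(1+\sum\bar\beta_j(-\zeta)^{-j}\Big)\in V_k .
\]
This system has the solution $\alpha_j=\beta_j=\chi_j$, and it is nonsingular. Indeed, a nonzero homogeneous solution would give a polynomial $h\ne0$ of degree less than $k$ with $h(\zeta)e^\zeta-h(-\zeta)e^{-\zeta}=O(\zeta^{2k+1})$. The Wronskian of these two terms would then be $O(\zeta^{2k})$. But it is a polynomial of degree exactly $2\deg h<2k$.

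Therefore $\alpha_j-\chi_j$ and $\beta_j-\chi_j$ are of class $S^{-1}$ for large $r$. All the assertions follow.
\end{proof}

Thus $u_{k,c}\in S^{-2}$ is a lump type solution, and in the original variables it satisfies \eqref{asy}.

\section{Classification of the lump type solutions}\label{S3}

In this section $u$ is an arbitrary lump type solution of \eqref{B}.

\subsection{Decay at infinity}
Let $D=\xi^4+12\xi^2+3\eta^2$. Let $T_1$ and $T_2$ be the Fourier multipliers with symbols $\xi^2/D$ and $\xi\eta/D$. Split the symbols of $T_1$, $T_2$ and $\partial_xT_1$ smoothly at unit frequency. The low frequency parts satisfy Mikhlin's estimates. The high frequency parts satisfy
\[
|\partial_\xi^a\partial_\eta^b(\cdot)|\le C_{ab}(\xi^4+\eta^2)^{-(1+a+2b)/4}.
\]
By dyadic decomposition, all three operators are bounded on $L^q$ for $1<q<\infty$, and their kernels have the form
\begin{equation}\label{kernel}
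G=G'+G'',\qquad|G'|\le C(1+r)^{-2},\qquad(1+r)^2G''\in L^1 .
\end{equation}
We also use that a tempered distribution annihilated by $\partial_x^4-12\partial_x^2-3\partial_y^2$ is a polynomial.

\begin{lemma}\label{decay}
There is a smooth real $v$ with $v_x=u$, $\mathcal N(v)=0$ and
\[
|u|+|u_x|+|u_{xx}|+|u_y|+|v_y|\le C(1+r)^{-2}.
\]
\end{lemma}

\begin{proof}
\emph{Step 1: $\nabla u\in L^2$.} Write \eqref{B} in divergence form,
\[
u_{xxxx}-((12-6u)u_x)_x-3u_{yy}=0 .
\]
Here $12-6u\ge6$ outside a fixed ball. Let $\omega$ be a standard cutoff equal to $1$ on $B_R$ and supported in $B_{2R}$, with $R\ge1$. Test the equation with $\omega^4u$. Since $u$ is bounded, Young's inequality gives
\[
I:=\int\omega^4(u_{xx}^2+|\nabla u|^2)\le C+CR^{-2}\int\omega^2u_x^2 .
\]
Moreover,
\[
\int\omega^2u_x^2=-\int\omega^2uu_{xx}+\tfrac12\int(\omega^2)_{xx}u^2\le CR\sqrt I+C .
\]
So $I$ is bounded independently of $R$.

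\emph{Step 2: $u\in L^2$.} By Step 1, $u_x=T_1(6uu_x)$ and $u_y=T_2(6uu_x)$. Write $6u=U_0+U_1$, with $U_0$ compactly supported and $\|U_1\|_\infty$ small. Then $1-T_1U_1$ is invertible both on $L^2$ and on $L^2\cap L^{4/3}$. The function $(1-T_1U_1)u_x=T_1(U_0u_x)$ lies in the second space. Hence $u_x\in L^{4/3}$, and then $u_y\in L^{4/3}$. Sobolev's inequality gives $u\in L^4$, and so $u=T_1(3u^2)\in L^2$.

\emph{Step 3: pointwise bounds.} We use a standard weighted argument, as in \cite{BL,dBS}. Let $\varrho=\min(1+r,M)^2$, so that $\varrho(X)\le2\varrho(X')+2(1+|X-X'|)^2$. From $u=3G*u^2$ and \eqref{kernel} we get, with constants independent of $M$,
\[
\|\varrho u\|_\infty\le C_R+C\left(\|u\|_{L^2(r>R)}+\|u\|_{L^\infty(r>R)}\right)\|\varrho u\|_\infty .
\]
Taking $R$ large and letting $M\to\infty$ gives $|u|\le C(1+r)^{-2}$.

Define $v$ by $\nabla v=(T_1(3u^2),T_2(3u^2))$. Comparing symbols shows that $\mathcal N(v)=0$, and $v$ is smooth because $u$ is. By \eqref{kernel}, our three operators map functions of size $O((1+r)^{-4})$ to functions of size $O((1+r)^{-2})$. We apply this first to $v_y$ and $u_x=\partial_xT_1(3u^2)$, and then to $u_{xx}=\partial_xT_1(6uu_x)$ and $u_y=T_2(6uu_x)$.
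\end{proof}

\subsection{Rationality of the eigenfunction}
For $\Phi=(\psi,\psi_x,\psi_{xx})^T$, the equations $P\psi=\Lambda\psi$ and $\psi_y=iH\psi$ take the form
\begin{equation}\label{sys}
\Phi_x=(J+W_1)\Phi,\qquad\Phi_y=(iJ^2+W_2)\Phi .
\end{equation}
Here $J$ is the companion matrix of $p-\Lambda$. The matrices $W_1,W_2$ do not depend on $\Lambda$ and are $O((1+r)^{-2})$ by Lemma \ref{decay}. Only the first two entries of the last row of $W_1$ are nonzero. By \eqref{Lax} the system is compatible, so it has a fundamental matrix on $\R^2$ that is entire in $\Lambda$.

Let $\lambda_1=\lambda,\lambda_2,\lambda_3$ be the roots of $p-p(\lambda)$. They are distinct unless $\lambda\in\{\pm1,\pm2\}$. Let $Z$ be the matrix with columns $(1,\lambda_j,\lambda_j^2)^T$.

\begin{lemma}\label{Jost}
For $\lambda\notin\{\pm1,\pm2\}$ and $\Lambda=p(\lambda)$, the system \eqref{sys} has exactly one solution $\Phi(\lambda)$ with $e^{-\theta(\lambda)}\Phi\to(1,\lambda,\lambda^2)^T$ as $r\to\infty$. It is holomorphic in $\lambda$.
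\end{lemma}

\begin{proof}
For $j\ne l$, the linear function $\re(\theta(\lambda_j)-\theta(\lambda_l))$ of $X$ is not identically zero. Otherwise $\lambda_j$ and $\lambda_l$ would both be imaginary, whereas $p$ is injective on $i\R$. So for all but finitely many unit vectors $\mathbf n$, the numbers $\omega_j=\partial_{\mathbf n}\theta(\lambda_j)$ have distinct real parts. Fix such an $\mathbf n$.

Put $\mu=e^{-\theta(\lambda)}Z^{-1}\Phi$. On the line $L_t=\{s\mathbf n+t\mathbf n^\perp:s\in\R\}$ the system reads
\[
\partial_s\mu_j=(\omega_j-\omega_1)\mu_j+(W\mu)_j,\qquad|W|\le C|Z||Z^{-1}|(1+r)^{-2}.
\]
Its bounded solutions with $\mu_1(-\infty)=1$ are the bounded solutions of
\begin{equation}\label{int}
\mu_j(s)=\delta_{j1}+\int_{\mp\infty}^se^{(\omega_j-\omega_1)(s-s')}(W\mu)_j(s')\,ds' .
\end{equation}
The lower limit is $-\infty$ if $\re\omega_j\le\re\omega_1$, and $+\infty$ otherwise. Such a solution tends to $(1,0,0)$ as $s\to-\infty$, and to some $(\beta,0,0)$ as $s\to+\infty$. Let $t_0=C_0|Z||Z^{-1}|$, where $C_0$ is large and depends only on $u$. For $|t|\ge t_0$, \eqref{int} is a contraction, and its solution satisfies
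\begin{equation}\label{far}
|\mu-(1,0,0)|\le t_0/|t| .
\end{equation}

Take this solution on $L_{t_0}$ and extend it to $\R^2$ by \eqref{sys}. As $s\to\pm\infty$, the coefficient matrix of the equation for $\partial_t\mu$ tends to a diagonal matrix whose first entry is zero. Hence $\mu$ is bounded on every $L_t$ and has the same two limits there, locally uniformly in $t$. So \eqref{int} holds on every $L_t$, and \eqref{far} holds for all $|t|\ge t_0$. Letting $t\to\infty$ gives $\beta=1$. Thus $\mu\to(1,0,0)$ as $r\to\infty$.

The construction is holomorphic in $\lambda$, because $\mathbf n$ and the initial line can be kept fixed locally. Finally, the three solutions $\Phi(\lambda_j)$ form a basis. If $\sum\gamma_j\Phi(\lambda_j)=o(e^{\theta(\lambda)})$, then each $\gamma_je^{\theta(\lambda_j)-\theta(\lambda)}$ tends to zero in all directions, so $\gamma_j=0$. This proves uniqueness.
\end{proof}

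Write the first component of $\Phi(\lambda)$ as $\psi=me^\theta$.

\begin{lemma}\label{rational}
The function $m$ is rational in $\lambda$, has poles only at $\pm1$, and satisfies $m(\infty)=1$. The orders of the poles are bounded in $X$. The polar coefficients of $m,m_x,m_{xx}$ tend to zero as $r\to\infty$.
\end{lemma}

\begin{proof}
The last column of $Z^{-1}$ has entries $1/p'(\lambda_j)$. Hence for large $\lambda$ we have $Z^{-1}W_1Z=O(|\lambda|^{-1}(1+r)^{-2})$. If the $\re\lambda_j$ are distinct, \eqref{int} with $\mathbf n=(1,0)$ gives $m=\mu_1+\mu_2+\mu_3=1+O(|\lambda|^{-1})$. These $\lambda$ are dense, so the estimate holds for all large $\lambda$.

Next let $\delta=|\Lambda+2|^{1/2}$ be small. The roots lie within $O(\delta)$ of $1,1,-2$, and $|Z||Z^{-1}|\le C/\delta$. Choose $\mathbf n$ nearly horizontal. By \eqref{far}, $|\mu|\le2$ at a point $(0,y_0)$ with $y_0=C_1/\delta$. For $|y|\le y_0$ the numbers $e^{i\lambda_j^2y}$ are bounded. Hence $|\Phi(0,y_0)|\le C$, and Newton's interpolation formula gives $|e^{iyJ^2}|\le C(1+|y|)$ for these $y$. Integrating the second equation of \eqref{sys} downwards, we get for $0\le y\le y_0$
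\[
|\Phi(0,y)|\le C(1+y_0)+C\int_y^{y_0}\frac{|\Phi(0,y')|}{1+y'}\,dy' .
\]
By Gronwall's inequality, $|\Phi(0,0)|\le C\delta^{-C}$. So $\Phi$ has at most poles at $\lambda=1$ and $\lambda=-2$, of order bounded in $X$. The same argument applies at $\lambda=-1$ and $\lambda=2$.

Thus $m$ is rational. Since $m-1$, $m_x$ and $m_{xx}$ tend to zero as $r\to\infty$ for each regular $\lambda$, so do their polar coefficients.

Suppose that there is a pole at $-2$. The leading Laurent coefficient of $\Phi$ is then a nonzero solution $\Phi_0$ for $\Lambda=-2$, and $\Xi=e^{2x}\Phi_0$ tends to zero as $x\to+\infty$. The matrix $J+2$ has eigenvalues $0,3,3$, so $e^{s(J+2)}$ is bounded for $s\le0$. Therefore $|\Xi(x,y)|\le C\int_x^\infty|W_1||\Xi|\,dx'$, which forces $\Xi=0$. This is a contradiction. A pole at $2$ is excluded in the same way, using $x\to-\infty$.
\end{proof}

\subsection{Proof of the classification}

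\begin{proof}[Proof of Theorem \ref{T1}]
We show that the function $\psi$ of Lemma \ref{rational} satisfies \eqref{C} for some $(k,c)$. Near $\kappa=0$ the roots are $\lambda_1=\lambda(\kappa)$, $\lambda_2=\lambda(-\kappa)$ and $\lambda_3$. The last one is close to $-2$ and even in $\kappa$. Let $\Phi_j=\Phi(\lambda_j)$ and $\psi_j=\psi(\lambda_j)$. The determinant $\Delta=\det(\Phi_1,\Phi_2,\Phi_3)$ is independent of $x$, because $J+W_1$ is trace free. Letting $x\to\infty$ gives
\begin{equation}\label{det}
\Delta=e^{6iy}\det Z=\kappa\cdot(\text{an even holomorphic function, nonzero at }\kappa=0).
\end{equation}

Let $k\ge0$ be the order of the pole of $\Phi_1$ at $\kappa=0$. Suppose that for some $1\le n\le k$ we have found an odd polynomial $c$ of degree less than $2n-1$ such that
\[
\kappa^ke^c\nu\Phi_1=\Phi_+(\kappa^2)+\kappa^{2n-1}\Phi_-(\kappa^2),
\]
with $\Phi_\pm$ holomorphic. This holds for $n=1$ with $c=0$. Both $\Phi_\pm$ solve \eqref{sys} for $\Lambda=-2+3\kappa^2$, and $\Phi_+(0)\ne0$. We have
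\[
\nu(\kappa)\nu(-\kappa)\Delta=\pm2\kappa^{2n-1-2k}\det(\Phi_+,\Phi_-,\Phi_3).
\]
By \eqref{det}, the solutions $\Phi_+$, $\Phi_-$, $\Phi_3$ are linearly dependent at $\kappa=0$. As $x\to-\infty$ the first two decay exponentially, by Lemma \ref{rational}, while $\Phi_3$ grows like $e^{-2x}$. Hence $\Phi_-(0)=-c_n\Phi_+(0)$ for a constant $c_n$. Adding $c_n\kappa^{2n-1}$ to $c$ replaces $n$ by $n+1$. After $k$ steps we obtain $e^c\nu\psi\in V_k$.

For the second condition in \eqref{C}, note that $P^t\psi^*=p(\lambda)\psi^*$. Put $\psi_l^*=\psi^*(\lambda_l)$. Then the expression
\[
\psi_{j,xx}\psi_l^*-\psi_{j,x}\psi_{l,x}^*+\psi_j\psi_{l,xx}^*+\left(\tfrac32u-3\right)\psi_j\psi_l^*
\]
is independent of $x$. Let $x$ tend to infinity in a direction in which $e^{(\lambda_j-\lambda_l)x}$ stays bounded. We find that the expression equals $p'(\lambda_j)\delta_{jl}$. Cramer's rule now gives
\[
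\psi_1^*=p'(\lambda_1)\,\frac{\psi_2\psi_{3,x}-\psi_3\psi_{2,x}}\Delta .
\]
Since $\nu^2p'(\lambda_1)=6\kappa$, this can be written as
\[
e^{-c}\nu\psi^*=\frac{6\kappa}{\nu(\kappa)\nu(-\kappa)\Delta}\left(f\psi_{3,x}-\psi_3f_x\right),\qquad f=e^{-c(\kappa)}\nu(-\kappa)\psi_2 .
\]
Here $f$ is the reflection of $e^c\nu\psi$, so $f,f_x\in V_k$. All the other factors are even and holomorphic. This proves \eqref{C}.

If $k=0$, then $m$ has no poles, so $m=1$ and $u=0$. Hence $k\ge1$, and $\psi$ is the function of Lemma \ref{exist}. Since the equation $\psi_y=iH\psi$ determines $u$, we get $u=u_{k,c}$.

The integer $k$ is determined by \eqref{asy}. If $u_{k,c}=u_{k,c'}$, the two functions $\psi$ agree by Lemmas \ref{large} and \ref{Jost}. For large $r$ their pole at $1$ has order exactly $k$, because $\chi_k\ne0$. Hence $e^{c-c'}$ is even up to $O(\kappa^{2k+1})$, and $c=c'$.

Finally, $\overline{\psi(\bar\lambda;x,-y)}$ and $\psi^*(\lambda;-x,-y)$ are the functions of Lemma \ref{exist} for $\bar c$ and $-c$. Therefore
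\[
u_{k,c}(x,-y)=u_{k,\bar c}(x,y),\qquad u_{k,c}(-x,-y)=u_{k,-c}(x,y),
\]
which proves the last assertion.
\end{proof}

\section{Nondegeneracy of the lump type solutions}\label{S4}

Fix $u=u_{k,c}$. Let $\cH$ be the space of real functions $w$ with $\nabla w,w_{xx}\in L^2$, taken modulo constants. The map $w\mapsto w_x$ identifies $\cH$ with $E$. The space $C_c^\infty$ is dense in $\cH$, because a function orthogonal to it is a polynomial with gradient in $L^2$. Under this identification, the quadratic form of $\mathcal L$ is a positive multiple of
\[
\cB(w,w)=\int w_{xx}^2+12w_x^2+3w_y^2-6uw_x^2 ,
\]
the form of $A$. Linear and bilinear maps on $\cH$ are extended $\C$-linearly to its complexification $\cH_\C$.

\subsection{Products of Laurent coefficients}
For $j,l\ge0$, let $a_j$ be the coefficient of $\kappa^{2j-k}$ in $e^c\nu\psi$, and let $b_l$ be the coefficient of $\kappa^{2l-k}$ in $e^{-c}\nu\psi^*$. By \eqref{C}, the only other powers in these two series are $\kappa^{k+1},\kappa^{k+3},\dots$. Put
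\[
e_{jl}=a_jb_l,\qquad K_d=\sum_{j+l=d}e_{jl},\qquad\Gamma_{jl}(w)=\langle w_x,e_{jl}\rangle ,
\]
with $e_{jl}=0$ if an index is negative. For $d\le k$, $K_d$ is the coefficient of $\kappa^{2(d-k)}$ in $\nu^2\psi\psi^*$. Cauchy's formula on $|\zeta|=1$ and \eqref{bessel} show that $z^{2(k-j-l)}e_{jl}$ is, for large $r$, a constant plus a function of class $S^{-1}$. They also give
\begin{equation}\label{Kd}
K_d=z^{2(d-k)}\left(\rho_{k-d}+O(r^{-1})\right),\qquad0\le d\le k .
\end{equation}
In particular:
\begin{itemize}
\item $e_{jl}\in S^{2(j+l-k)}$ for all $j,l$;
\item $e_{jl}\in\cH_\C$ if $j+l\le k$;
\item $e_{jl}\in L^2$, and so $\Gamma_{jl}$ is continuous on $\cH$, if $j+l\le k-1$.
\end{itemize}
Apply Lemma \ref{square} to $\psi(\lambda(\kappa))\psi^*(\lambda(\kappa'))$, for which $\Lambda-\Lambda'=3(\kappa^2-\kappa'^2)$. Comparing coefficients gives
\begin{equation}\label{Ae}
Ae_{jl}=12\,\partial_x(e_{j-1,l}-e_{j,l-1}).
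\end{equation}
Let $\cG_d$ be the complex span of the $e_{jl}$ and $\bar e_{jl}$ with $j+l\le d$, and let $\cG_{-1}=\{0\}$. By \eqref{Ae}, $A\sum_{n=0}^je_{n,j+l+1-n}=-12\partial_xe_{jl}$. Hence
\begin{equation}\label{AG}
A\cG_d=\partial_x\cG_{d-1},\qquad d\ge0 .
\end{equation}

For an array $\gamma=(\gamma_{jl})_{j+l\le k}$ of complex numbers, extended by zero, put
\[
e[\gamma]=\re\sum\gamma_{jl}e_{jl},\qquad(B\gamma)_{jl}=12(\gamma_{j+1,l}-\gamma_{j,l+1}).
\]
Then $Ae[\gamma]=\partial_xe[B\gamma]$. The map $B$ is nilpotent, and $B\gamma=0$ exactly when $\gamma_{jl}$ depends only on $j+l$.

\begin{lemma}\label{indep}
The map $\gamma\mapsto e[\gamma]\in\cH$ is injective on the arrays with $\gamma_{k0}=0$.
\end{lemma}

\begin{proof}
Suppose that $\gamma\ne0$, $\gamma_{k0}=0$ and $e[\gamma]=0$ in $\cH$. Since $\partial_x$ is injective on $\cH$, we get $e[B^n\gamma]=0$ for all $n$. The last nonzero array $B^n\gamma$ depends only on $j+l$, and it vanishes for $j+l=k$. So $\re\sum_{d<k}\gamma_d'K_d$ is constant, for some $\gamma_d'$ not all zero. This contradicts \eqref{Kd}.
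\end{proof}

\subsection{The completeness relation}
For $s,t\in\R$ define
\[
\Psi_{st}=\psi(is)\overline{\psi(it)},\qquad\cF w(s,t)=\langle w_x,\Psi_{st}\rangle,\qquad\Omega=s^3+3s-t^3-3t .
\]
With $\xi=s-t$ and $\sigma=s+t$, we have
\[
\Psi_{st}=m(is)\overline{m(it)}\,e^{i\xi x-i\xi\sigma y},\qquad4\Omega=\xi(\xi^2+3\sigma^2+12).
\]
Lemma \ref{square} gives
\begin{equation}\label{APsi}
A\Psi_{st}=-4i\Omega\,\partial_x\Psi_{st}.
\end{equation}

\begin{proposition}\label{complete}
For real $\varphi,w\in C_c^\infty(\R^2)$,
\begin{multline}\label{comp}
\lim_{L\to\infty}\iint_{[-L,L]^2}\sgn(s-t)\,\langle\varphi,\Psi_{st}\rangle\,\overline{\cF w}\,ds\,dt\\
=2\pi^2i\,\langle\varphi,w\rangle-4\pi i\re\sum_{j+l+j'+l'=2k-1}\frac{\langle\varphi,e_{jl}\rangle\,\Gamma_{j'l'}(w)}{2(j+l'-k)+1}.
\end{multline}
\end{proposition}

\begin{proof}
Take two points $X,X'$. Put $(a,b)=X-X'$, $\Theta=\lambda a+i\lambda^2b$ and
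\[
f=\psi(\lambda;X)\,\psi^*(\lambda;X')=ne^\Theta .
\]
The factor $n$ is rational in $\lambda$ and $n(\infty)=1$. We compute, as a distribution in $(X,X')$, the limit of
\[
I_L=\iint_{[-L,L]^2}\sgn(s-t)\,f(is)\overline{f(it)}\,ds\,dt .
\]
The double integral in \eqref{comp} is $I_L$ tested against $\varphi(X)w_x(X')$.

By \eqref{nores}, $f$ has a meromorphic primitive $F$ near each of the points $\pm1$. Let $g$ be the sum of the two polar parts of $e^{-\Theta}F$. Then $n-g'-\Theta'g$ is a bounded rational function of $\lambda$ without poles. So it is a constant $\beta=\beta(X,X')$, and
\begin{equation}\label{prim}
f=(ge^\Theta)'+\beta e^\Theta .
\end{equation}
The function $\beta$ is smooth, and letting $\lambda\to\infty$ shows that $\beta=1$ when $b=0$.

Put $h(s)=-i(ge^\Theta)(is)$ and $\epsilon(s)=e^{\Theta(is)}=e^{isa-is^2b}$. Then
\[
f(is)\overline{f(it)}=h'(s)\overline{f(it)}+\beta\epsilon(s)\overline{h'(t)}+|\beta|^2\epsilon(s)\overline{\epsilon(t)} .
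\]
Integrate the first term in $s$ and the second in $t$. We have $h(\pm L)=O(L^{-1})$, and van der Corput's lemma gives $|\int_{-L}^L\epsilon|\le C|b|^{-1/2}$. Hence, locally uniformly in $(X,X')$,
\begin{equation}\label{IL}
I_L=|\beta|^2I_L^0+2\int_{-iL}^{iL}(gn^*+\beta g^*)\,d\lambda+O\left(L^{-1}(1+|b|^{-1/2})\right),
\end{equation}
where $I_L^0=\iint_{[-L,L]^2}\sgn(s-t)\epsilon(s)\overline{\epsilon(t)}\,ds\,dt$. The error tends to zero in $L^1_{\rm loc}$.

In the variables $\xi=s-t$ and $\eta=s^2-t^2$,
\[
I_L^0=\iint_{|\eta|\le|\xi|(2L-|\xi|)}e^{i\xi a-i\eta b}\,\frac{d\xi\,d\eta}{2\xi}.
\]
The domain is symmetric in $\xi$ and exhausts the plane up to a null set. Pair with a test function, symmetrize in $\xi$ and use dominated convergence. This gives $I_L^0\to i\pi^2\sgn(a)\delta(b)$. The factor $|\beta|^2$ does not change this limit. Tested against $\varphi(X)w_x(X')$, it yields $2\pi^2i\langle\varphi,w\rangle$.

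The second term in \eqref{IL} has a rational integrand of size $O(\lambda^{-1})$. It therefore converges, locally uniformly, to
\[
2\pi i\,(\Res_{-1}-\Res_1)(gn^*+\beta g^*).
\]
By \eqref{prim}, $F-ge^\Theta$ is a primitive of $\beta e^\Theta$, and $f^*=-(g^*e^{-\Theta})'+\bar\beta e^{-\Theta}$. One integration by parts shows that $gn^*+\beta g^*$ and $Ff^*$ have the same residues. Let $R=\Res_1Ff^*$. Since $(F^*)'=-f^*$, we have $\Res_{-1}Ff^*=-\overline{\Res_1F^*f}=-\bar R$. So the second term tends to $-4\pi i\re R$.

It remains to compute $R$. In the coordinate $\kappa$,
\begin{align*}
f\,d\lambda&=\Big(\sum_{j,l'}a_j(X)b_{l'}(X')\kappa^{2(j+l'-k)}+\cdots\Big)d\kappa,\\
f^*d\lambda&=\Big(\sum_{j',l}a_{j'}(X')b_l(X)\kappa^{2(j'+l-k)}+\cdots\Big)d\kappa .
\end{align*}
The omitted terms are positive odd powers, and even powers of order at least $2k+2$. They do not contribute to $R$. Hence
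\[
R=\sum_{j+l+j'+l'=2k-1}\frac{e_{jl}(X)\,e_{j'l'}(X')}{2(j+l'-k)+1},
\]
and \eqref{comp} follows.
\end{proof}

Now take $\varphi=Aw$ in \eqref{comp}. By \eqref{APsi} and \eqref{Ae},
\[
\langle Aw,\Psi_{st}\rangle=4i\Omega\,\cF w,\qquad\langle Aw,e_{jl}\rangle=-12\left(\Gamma_{j-1,l}(w)-\Gamma_{j,l-1}(w)\right).
\]
Shifting the indices and using monotone convergence, we obtain for real $w\in C_c^\infty$
\begin{equation}\label{energy}
\cB(w,w)=\frac2{\pi^2}\iint_{\R^2}|\Omega||\cF w|^2ds\,dt+\frac{48}\pi\re\sum_{j+l+j'+l'=2k-2}\frac{\Gamma_{jl}(w)\,\Gamma_{j'l'}(w)}{4(j+l'-k+1)^2-1}.
\end{equation}
To extend this identity to $\cH$, let
\[
\cY=\{w\in\cH:\Gamma_{jl}(w)=0\text{ for }j+l\le k-2\}.
\]
This is a closed subspace of real codimension at most $k(k-1)$. Let $\Gamma(w)\in\C^k$ be the vector with entries $\Gamma_{jl}(w)$, $j+l=k-1$.

\begin{lemma}\label{ext}
The map $\cF$ extends to a bounded map from $\cH$ to $L^2(|\Omega|\,ds\,dt)$. There is a complex quadratic form $q$ on $\C^k$ such that
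\begin{equation}\label{Y}
\cB(w,w)=\frac2{\pi^2}\iint|\Omega||\cF w|^2+\re q(\Gamma(w))\qquad\text{for }w\in\cY .
\end{equation}
If $w,\tilde w\in\cH_\C$ and $Aw=\tilde w_x$, then $4i\Omega\,\cF w=\cF\tilde w$.
\end{lemma}

\begin{proof}
For $w\in\cY\cap C_c^\infty$, only the terms with $j+l=j'+l'=k-1$ survive in \eqref{energy}. This gives \eqref{Y}, and with it the boundedness of $\cF$, on $\cY\cap C_c^\infty$. Since $C_c^\infty$ is dense, it contains a finite-dimensional complement of $\cY$, and $\cY\cap C_c^\infty$ is dense in $\cY$. On the complement, $\cF$ takes values in $L^2(|\Omega|)$ by \eqref{energy}. The first two assertions follow.

For $h\in C_c^\infty(\{s\ne t\})$, let $\Psi_h=\iint h\Psi_{st}\,ds\,dt$. The map $(s,t)\mapsto(\xi,\xi\sigma)$ is a diffeomorphism off the diagonal. By Lemma \ref{large} and integration by parts, $\Psi_h$ is a Schwartz function. By density, $\iint h\,\cF w=\langle w_x,\Psi_h\rangle$ for all $w\in\cH_\C$. If $Aw=\tilde w_x$, then \eqref{APsi} gives
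\[
\iint h\,\cF\tilde w=\langle w,A\Psi_h\rangle=\iint4i\Omega h\,\cF w .\qedhere
\]
\end{proof}

\subsection{Proof of the nondegeneracy}

\begin{proposition}\label{ker}
The kernel of $A$ in $\cH$ consists of the functions $\re\sum_{d=0}^{k-1}\gamma_dK_d$ with $\gamma_d\in\C$. It has dimension $2k$.
\end{proposition}

\begin{proof}
These functions lie in the kernel by \eqref{Ae}, and they span a space of dimension $2k$ by Lemma \ref{indep}.

Conversely, let $w\in\cH$ and $Aw=0$. Then $\cF w=0$ by Lemma \ref{ext}. If $j+l\le k-1$, then \eqref{AG} gives $\partial_xe_{jl}=-Ag$ for some $g\in\cG_k\subset\cH_\C$. By density, $\Gamma_{jl}=\cB(\cdot,g)$ on $\cH$. Hence $\Gamma_{jl}(w)=0$ for $j+l\le k-1$.

Let $\phi\in C_c^\infty$ be real, with $\Gamma_{jl}(\phi)=0$ for $j+l\le k-1$. We claim that
\begin{equation}\label{Fphi}
|\cF\phi|\le C\min(|\xi|,|\xi|^{-1}).
\end{equation}
For $|\xi|\ge1$ this follows from an integration by parts in $x$. For $|\xi|\le1$ we use $m(is)-1=O((1+|s|)^{-1})$ and $|\sigma|\le2|s|+1$. They give, on the support of $\phi$,
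\[
\Psi_{st}=e^{-i\xi\sigma y}+\left(|m(is)|^2-1\right)+O(\xi).
\]
The first term is independent of $x$. The second is the sum of the polar parts of $\psi\psi^*$, and so it is a linear combination of the $K_d$ and $\bar K_d$ with $d\le k-1$. Both terms are annihilated by $\langle\phi_x,\cdot\rangle$, which proves \eqref{Fphi}. It follows that $\iint|\cF\phi|^2/|\Omega|<\infty$.

Now use \eqref{comp} with $\varphi=\phi_x$. The left side is $\iint\sgn(s-t)\cF\phi\,\overline{\cF w}$. On the right side, only terms with $j'+l'\le k-1$ remain. So both sides are continuous in $w\in\cH$, and the identity holds for our kernel element. It gives $\langle\phi,w_x\rangle=0$.

This holds for every $\phi$ that annihilates the finitely many functions $\partial_x\re e_{jl}$ and $\partial_x\im e_{jl}$ with $j+l\le k-1$. Therefore $w=e[\gamma]$ for an array supported in $j+l\le k-1$. From $Aw=0$ and Lemma \ref{indep} we get $B\gamma=0$, so $w$ has the stated form.
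\end{proof}

\begin{proof}[Proof of Theorem \ref{T2}]
We may assume that $\phi$ is real. Since $u\phi\in L^2$ and $\phi\to0$, the equation gives $\phi=T_1(6u\phi)$. Define $w$ by $\nabla w=(T_1(6u\phi),T_2(6u\phi))$. Then $w\in\cH$, $w_x=\phi$ and $Aw=0$. So Proposition \ref{ker} applies.

It remains to identify the kernel with the derivatives in $c$. Let a dot denote the derivative along a real curve of parameters. By \eqref{C}, both $e^c\nu(\dot\psi+\dot c\psi)$ and $e^{-c}\nu(\dot\psi^*-\dot c\psi^*)$ belong to $V_k$. Hence
\[
-\Res_1\dot\psi\psi^*=\Res_1\dot\psi^*\psi=\Res_1\dot c\,\psi\psi^*=\sum_{j=1}^k\dot c_jK_{k-j}.
\]
The rational function $\dot\psi\psi^*=\dot mm^*$ equals $\dot m_1\lambda^{-1}+O(\lambda^{-2})$ at infinity. Adding its residues at $1$ and $-1$, we get
\[
\dot v=-2\dot m_1=4\re\sum_{j=1}^k\dot c_jK_{k-j}.
\]
Thus the $2k$ partial derivatives of $v$ form a basis of the kernel of $A$. Their $x$-derivatives are the functions in the theorem.
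\end{proof}

\section{Morse index and orbital instability}\label{S5}

\subsection{The Morse index}

\begin{lemma}\label{iso}
We have $\cF g=0$ for $g\in\cG_k$, and $e[\gamma]\in\cY$ for every array $\gamma$.
\end{lemma}

\begin{proof}
By \eqref{AG} and Lemma \ref{ext}, $\cF$ vanishes on $\cG_d$ for $d=0,\dots,k$, by induction on $d$.

For the second assertion it suffices to show that $\langle g_x,h\rangle=0$ for $g\in\cG_d$, $h\in\cG_{d'}$ and $d+d'\le2k-2$. We use induction on $d$, the case $d=-1$ being trivial. By \eqref{AG}, $h_x=A\tilde h$ and $Ag=\tilde g_x$ with $\tilde h\in\cG_{d'+1}$ and $\tilde g\in\cG_{d-1}$. The orders of the classes $S^n$ containing $g$ and $\tilde h$ add up to $2(d+d'+1-2k)\le-2$. So we may integrate by parts:
\[
\langle g_x,h\rangle=-\langle g,A\tilde h\rangle=-\langle Ag,\tilde h\rangle=-\langle\tilde g_x,\tilde h\rangle=0 .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{T3}]
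In suitable linear coordinates, $q=\zeta_1^2+\dots+\zeta_n^2$ with $n\le k$. So $\re q$ is nonnegative on a real subspace of $\C^k$ of codimension at most $k$, and nonpositive on another such subspace.

By \eqref{Y}, $\cB$ is nonnegative on a subspace of $\cH$ of codimension at most $k(k-1)+k$. Hence the Morse index is at most $k^2$.

For the opposite inequality, let $\mathcal E=\{e[\gamma]:\gamma_{k0}=0\}$. By Lemma \ref{indep}, its real dimension is $k(k+1)+2k$. By Lemma \ref{iso} and \eqref{Y}, $\cB(w,w)=\re q(\Gamma(w))$ on $\mathcal E$. So $\cB$ is nonpositive on a subspace of dimension at least $k^2+2k$.

Since $E\subset H^{1/2}$ and $u\to0$, the form $\cB$ is a compact perturbation of a coercive form on $\cH$. A subspace on which it is nonpositive therefore has dimension at most the Morse index plus the dimension of the kernel. The kernel has dimension $2k$ by Proposition \ref{ker}. Hence the Morse index is at least $k^2$.
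\end{proof}

\begin{remark}\label{R}
For $k=2$, the proof gives a nonpositive subspace of dimension $8$ and a kernel of dimension $4$, so the index cannot be $3$. The value $4$ also agrees with the following heuristic count, which is not used above. When $u_{2,c}$ consists of three distant lumps at points $z_1,z_2,z_3$, each lump supplies one negative direction. The six translation modes are governed by the Hessian of $\re\sum_{j<l}(z_j-z_l)^{-2}$. At an equilateral triangle this is the real part of a complex quadratic form of rank one, and it supplies a fourth negative direction.
\end{remark}

\subsection{Orbital instability}

\begin{proof}[Proof of Theorem \ref{T4}]
For small $\varepsilon>0$, define a new coordinate $\kappa_\varepsilon$ near $\lambda=1$ by $\kappa=\kappa_\varepsilon+\varepsilon\kappa_\varepsilon^2$. Use it in place of $\kappa$ in the definitions of $V_k$, $\nu$ and \eqref{C}. In Section \ref{S2}, the relation $p=-2+3\kappa^2$ was needed only for the last two assertions of Proposition \ref{solves}. So we obtain functions $\psi_c^\varepsilon=me^\theta$, real $v_c^\varepsilon=-2m_1$ and $u_c^\varepsilon=\partial_xv_c^\varepsilon$ for which Lemma \ref{exist}, the equation $\psi_y=iH\psi$, \eqref{Pp} and Lemma \ref{large} all hold. The bounds are uniform for small $\varepsilon$. By dominated convergence, $(\varepsilon,c)\mapsto u_c^\varepsilon\in E$ is continuous, including at $\varepsilon=0$, where $u_c^0=u_{k,c}$.

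The odd part of $-4p=8-12(\kappa_\varepsilon+\varepsilon\kappa_\varepsilon^2)^2$ is $-24\varepsilon\kappa_\varepsilon^3$. Since $k\ge2$, we can put
\[
c(t)=c-24\varepsilon t\,(0,1,0,\dots,0),\qquad\tilde\psi=e^{-4tp}\,\psi_{c(t)}^\varepsilon .
\]
Then $\tilde\psi$ satisfies \eqref{C} with the same parameter $c$ for all $t$. Hence so does $(\partial_t+4P)\tilde\psi$, where $P$ is formed with $v=v_{c(t)}^\varepsilon$. It follows that $e^{4tp}(\partial_t+4P)\tilde\psi$ satisfies \eqref{C} with the parameter $c(t)$. By \eqref{Pp} this function is $e^\theta O(\lambda^{-1})$, so it vanishes by Lemma \ref{exist}.

Thus $\tilde\psi_t=-4P\tilde\psi$ and $\tilde\psi_y=iH\tilde\psi$. Cross-differentiation and \eqref{Lax} give $u_t+\mathcal N(v)=0$. So $u_{c(t)}^\varepsilon$ is a smooth rational solution of KP-I in the moving frame. As $\varepsilon\to0$, its value at $t=0$ tends to $u_{k,c}$ in $E$. Its value at $t=1/(24\varepsilon)$ tends to $u_{k,c'}$, where $c'=c-(0,1,0,\dots,0)$.

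The translates of $u_{k,c}$ form a closed subset of $E$, because distant translates tend weakly to zero and have the same norm. It remains to show that $u_{k,c'}$ is not one of them. Let $X_0=(x_0,y_0)$. The function $e^{-\theta(\lambda;X_0)}\psi(\lambda;X+X_0)$ satisfies \eqref{C} once the odd Taylor polynomial of $\theta(\lambda(\kappa);X_0)$ of degree $2k-1$ is added to $c$. So translation by $X_0$ changes $c_1$ into $c_1+x_0+2iy_0$. Since $c_1'=c_1$ and $c'\ne c$, the uniqueness in Theorem \ref{T1} shows that $u_{k,c'}$ is not a translate of $u_{k,c}$.
\end{proof}

\end{document}
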